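\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{On the complement of curves of self-intersection zero on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth curve with $C^2=0$ on a complex projective surface $X$ that does not map onto a curve of genus at least two, for instance a regular surface. We prove that $C$ has infinite Ueda type if and only if it is numerically proportional to a disjoint divisor, or splits in a double cover, or is pulled back from the anticanonical curve of a nine-point blow-up of the plane. This determines when $X\setminus C$ is Stein, and so answers Hartshorne's question for these surfaces. The proof is arithmetic.
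\end{abstract}

\maketitle

\section{Introduction}

This paper concerns function theory on $X\setminus C$, where $X$ is a smooth complex projective surface and $C$ is a smooth connected curve with $C^2=0$. Feklistov \cite{Fe} proved, for nef divisors in any dimension, that Hartogs extension fails on such a complement exactly when the divisor supports a fibre. The Hartogs property appears there as a weak form of an older problem of Hartshorne \cite[Problem VI.3.4]{Ha}: decide when $X\setminus C$ is Stein.

Write $N=\cO_C(C)$. This bundle is unitary flat, so it has a unitary flat extension to a neighbourhood of $C$.

\begin{definition}
The curve $C$ has \textbf{infinite Ueda type} if this extension is isomorphic to $\cO_X(C)$ on every thickening $kC$.
\end{definition}

If the type is finite and $C$ meets every other curve, then $X\setminus C$ is Stein \cite{Ue,Ne}. Ogus \cite{Og} found non-Stein complements without compact curves by blowing up nine points of a smooth plane cubic; see also \cite{Br}. Chen, Filip, Sun, Tosatti and Zhang \cite[Theorem 1.1]{CFSTZ} recently proved that $\cO_X(C)$ is unitary flat near $C$ for all these blow-ups. Koike and Takakura \cite{KT} then proved the same for every curve of infinite type. Thus $X\setminus C$ is Stein precisely when $C$ meets every other curve and has finite type, and Hartshorne's problem becomes the following one.

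\begin{question}
Which pairs $(X,C)$ have infinite Ueda type?
\end{question}

For torsion $N$ the answer is that $C$ supports a fibre \cite[Theorem 5.1, p.~109]{Ne}. The case where a power of $N$ extends to a flat bundle on $X$ is treated in \cite[Theorem 4.4]{CLPT}, and elliptic curves can be handled by the classification of surfaces. In general there are infinitely many obstructions, lying in the spaces $H^1(C,N^{-j})$, and the works above do not say when they all vanish. They do vanish in each of the following situations.

\begin{itemize}
\item[(A)] Some effective divisor disjoint from $C$ is numerically equivalent to a positive multiple of $C$.
\item[(B)] There is a finite double cover $X'\to X$, with $X'$ normal and connected, in which the preimage of $C$ consists of two disjoint copies of $C$.
\item[(C)] There is a dominant rational map $\pi\colon X\dashrightarrow S$, holomorphic near $C$, with $\pi^*E=nC$ near $C$ for some $n\ge1$. Here $S$ is the blow-up of $\PP^2$ at nine, possibly infinitely near, points of a smooth cubic, and $E$ is the strict transform of the cubic.
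\end{itemize}

We show that the list is complete under one hypothesis.

\begin{itemize}
\item[$(*)$] For every morphism $\pi$ from $X$ onto a smooth curve of genus at least two, the divisor class $\pi_*N$ is torsion.
\end{itemize}

This is vacuous if $X$ has no such morphism, in particular if $b_1(X)\le2$.

\begin{mainthm}
Let $C$ be a smooth connected curve with $C^2=0$ on a smooth complex projective surface $X$, and assume $(*)$. Then $C$ has infinite Ueda type if and only if \textup{(A)}, \textup{(B)} or \textup{(C)} holds. For non-torsion $N$, this is also equivalent to the existence of a closed formal logarithmic $1$-form along $C$ with nonzero residue.
\end{mainthm}

\begin{cor}
Under $(*)$, the surface $X\setminus C$ is Stein if and only if $C$ meets every other curve and neither \textup{(B)} nor \textup{(C)} holds.
\end{cor}

On simply connected surfaces, every counterexample therefore comes from that of Ogus.

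\begin{cor}
Suppose that $X$ is simply connected and $C$ meets every other curve. Then $X\setminus C$ fails to be Stein if and only if \textup{(C)} holds.
\end{cor}

The proof first treats surfaces over number fields. The N\'eron--Tate height of $N^k$ grows like $k^2$, and this replaces the missing positivity of $N$: a formal function whose first $k$ coefficients have height $o(k^2)$ is algebraic (Section \ref{s:lef}). The formal logarithmic form need not satisfy this bound, because it has denominators at primes where $N$ has small order. Modulo suitable primes, however, a multiple of $C$ moves in a pencil. A rigidity theorem for the Jacobian of the pencil (Section \ref{s:descent}) yields a global $2$-form on $X$, which cancels the denominators. The only exception occurs when the multiples of $N$ lie in finitely many translates of an elliptic curve, and it leads to (C).

The algebraization argument is in the tradition of the Chudnovskys, Andr\'e and Bost \cite{Bo}. Reducing modulo $p$ to make a divisor move is an idea of Totaro \cite{To}. An analytic cancellation of small divisors by a $2$-form underlies \cite{CFSTZ}.

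Section \ref{s:ex} gives examples, and Section \ref{s:pencil} discusses the hypothesis $(*)$, which we have not been able to remove.

\section{Preliminaries}

Until Section \ref{s:end} we assume that $N$ is non-torsion. We write $\hX$ for the formal completion of $X$ along $C$.

\subsection{Ueda theory and closed forms}

A \emph{closed form} will mean a closed section of $\Omega^1_{\hX}(\log C)$. It is \emph{regular} if its residue is zero. Functions on $kC$ and on $\hX$ are constant, since $H^0(C,N^{-j})=0$ for $j>0$. Hence a regular closed form is determined by its pull-back to $C$. For the same reason, if $C$ has infinite type, the isomorphisms on the thickenings $kC$ can be chosen compatibly. They give a flat connection on $\cO_{\hX}(C)$, that is, a closed form of residue one.

Let $J=\Pic^0(C)$, and let $P\subset J$ be the image of $\Pic^0(X)$. Let $B$ be the identity component of the Zariski closure of $\{N^j\}$, and let $n\ge1$ be minimal with $N^n\in B$. Put
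\[
D=nC,\qquad A=B^\vee,\qquad g=\dim A\ge1 .
\]
Duality gives $\phi\colon C\to A$ and $\cN\in\Pic^0(A)=B$ with $\phi^*\cN=N^n$. Let $\widehat T$ be the completion of the total space of $\cN$ along its zero section $A$. The complement of the zero section is a semi-abelian variety $G$, with Lie algebra $\mathfrak g$.

We say that $(X,C)$ is \emph{of abelian type} if, for every $k$, the bundle $\cO_{kC}(C)$ lies in a complete algebraic subgroup of $\Pic^0(kC)$. This holds in case (A). It also holds in case (B), where the two copies of $C$ are numerically equivalent on a resolution of $X'$ by the Hodge index theorem.

\begin{lemma}\label{l:hodge}
Let $L\in\Pic^0(X)$. If $H^1(X,L^{-1})\to H^1(C,L^{-1})$ is not injective, then $L|_C\cong N^i$ and $H^0(X,\Omega^1_X\otimes L((1-i)C))\ne0$ for some $i\ge1$. In particular, the map is injective for torsion $L$.
\end{lemma}

\begin{proof}
Hodge symmetry gives a nonzero $L$-valued holomorphic $1$-form, closed for the unitary connection, whose pull-back to $C$ is zero. Its local primitives vanishing on $C$ glue to a section of $L$ near $C$. Take for $i$ the order of this section along $C$.
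\end{proof}

\begin{lemma}\label{l:Phi}
If $(X,C)$ is of abelian type, then $\phi$ extends to $\Phi\colon\hX\to\widehat T$ with $\Phi^*A=D$, and $\Phi^*$ embeds $\mathfrak g^*$ in the space of closed forms. If moreover $B\subset P$, then \textup{(A)} holds.
\end{lemma}

\begin{proof}
The kernel of $\Pic^0(kC)\to J$ is a vector group, so complete subgroups inject into $J$. We obtain compatible liftings $B\to\Pic^0(kC)$ through $\cO_{kC}(D)$. Each is a line bundle on $kC\times B$, hence a morphism $kC\to A$. So $\phi$ extends to $\hX$ with $\phi^*\cN=\cO(D)$, and the canonical section of $\cO(D)$ defines $\Phi$. Injectivity of $\Phi^*$ is seen by taking residues and restricting to $C$.

If $N^n=L|_C$ with $L\in\Pic^0(X)$, then $\cO(D)\otimes L^{-1}$ lies in a complete subgroup on each $kC$, so it is trivial on $\hX$. The obstruction to lifting the $j$-th power of a trivialization from $jD$ to $X$ lies in $H^1(X,L^{-j})$. It restricts to zero on $C$, because a lift to $(j+1)D$ exists. Line subsheaves of $\Omega^1_X$ have bounded degree, so Lemma \ref{l:hodge} shows that the obstruction vanishes for large $j$. The zero divisor of the lift gives (A).
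\end{proof}

We shall use $(*)$ only through the following consequence.

\begin{itemize}
\item[$(*')$] Two independent holomorphic $1$-forms on $X$ whose pull-backs to $C$ lie in $\phi^*H^0(A,\Omega^1_A)$ have nonzero wedge product.
\end{itemize}

Indeed, otherwise they come from a map $\pi\colon X\to\Sigma$ onto a curve of genus at least two, by the Castelnuovo--de Franchis theorem. After complex conjugation, $\Lie B$ meets $\pi^*H^1(\Sigma,\cO)$ nontrivially. Then $\pi_*$ does not kill $B$, contrary to $(*)$.

\subsection{Algebraic functions along $C$}

The first lemma uses the standard description of algebraic formal functions by \'etale neighbourhoods; compare \cite[Chapter V]{Ha}.

\begin{lemma}\label{l:alg}
If \textup{(B)} fails, then every meromorphic function on $\hX$ that is algebraic over the function field of $X$ is rational. Moreover, $\Pic^0(X)\to J$ is injective.
\end{lemma}

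\begin{proof}
Let the function have degree $d>1$, and let $X'$ be the normalization of $X$ in the field it generates. As $\hX$ is normal, $X'\to X$ has a section over $\hX$. Hence it is \'etale along a copy $C'$ of $C$. For $d=2$ this is (B). For $d\ge3$, pull $C'$ back by the $d$ projections of a resolved Galois closure. We get $d$ disjoint nef divisors, which are numerically proportional by the Hodge index theorem. Three disjoint connected divisors with proportional classes are supported on fibres of a map to a curve \cite{To,Pe}. Then $N$ is torsion, a contradiction.

The kernel of $\Pic^0(X)\to J$ is finite by Lemma \ref{l:hodge}. A nonzero element would give a connected \'etale cover with a section over $\hX$, which we have just excluded.
\end{proof}

\begin{lemma}\label{l:rat}
If \textup{(A)} fails, then a closed form that is rational on $X$ is holomorphic on $X$.
\end{lemma}

\begin{proof}
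Its polar curves other than $C$ miss $C$. Since (A) fails, their intersection matrix is negative definite. The residue divisor is numerically trivial, so it is zero. The cohomology class of the form therefore comes from $H^1(X,\mathbb C)$, and its restriction to $C$ has type $(1,0)$. Some holomorphic form on $X$ thus has the same pull-back to $C$, and the two forms coincide.
\end{proof}

\subsection{An arithmetic Lefschetz-type property}\label{s:lef}

From here through Section \ref{s:g1}, everything is defined over a number field $K$, which we enlarge freely. Absolute values are normalized so that sums over places give absolute logarithmic heights. At a finite place $v$ we write $R$ for the ring of integers of $K_v$.

Fix $o\in C(K)$ and rational functions $z,w$ that are coordinates on $X$ at $o$, with $C=\{w=0\}$ locally. Consider discs $\{|z|_v<\rho_v\}$ in $C$ about $o$, with $\rho_v=1$ for almost all $v$. Write $\|\cdot\|_v$ for the supremum norm on the disc. A series $u=\sum u_j(z)w^j$ is \emph{moderate} if, for some such discs,
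\[
\sum_v\log^+\max_{j\le k}\|u_j\|_v=o(k^2).
\]
Moderate series form a ring that is stable under differentiation.

\begin{proposition}\label{p:lef}
Let $s_0,s_1$ be sections of a line bundle $\mathcal L$ on $\hX$, with $s_0(o)\ne0$. If $u=s_1/s_0$ is moderate, then it is algebraic over $K(X)$.
\end{proposition}

\begin{proof}
Embed $X$ projectively normally by $H\sim C+C'$, where $C'$ is a smooth connected curve missing $o$. Let $x_0$ be a homogeneous coordinate with $x_0(o)\ne0$. Fix a large integer $r$ and let $j\to\infty$. Constants are independent of $r$ unless indicated.

Consider
\[
\Psi=\sum_{i<r}Q_i\,x_0^{-j-r}u^i=\sum_k\Psi_k(z)w^k,
\]
where the $Q_i$ are forms of degree $j+r$ on $X$, written in a monomial basis. We require them to vanish to order $j$ along $C'$. In terms of Taylor coefficients at a point of $C'$, this is a system of $O(rj^2)$ linear equations, of height $O(j)$ by Eisenstein's theorem. Its solution space is $H^0(X,rH+jC)^r$, of dimension at least $r^2j/2$ by Riemann--Roch.

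Now $\Psi$ is the local expression of a section of $\mathcal L^r(rH+jC)$. If it has order $k$ along $C$, then $\Psi_k$ represents a nonzero section of
\[
\mathcal L^r(rH)|_C\otimes N^{j-k}.
\]
This bundle has degree $dr$, where $d=\deg\mathcal L(H)|_C$. We can therefore force order at least $\lfloor rj/8d\rfloor$ by at most $r^2j/4$ further equations, each of height $o_r(j^2)$. By Siegel's lemma \cite{BV}, there is a nonzero solution whose height is at most $O(1)$ plus the sum of the heights of the equations divided by the dimension of the solution space. This bound is $O(j^2/r)+o_r(j^2)$.

Suppose that $u$ is transcendental. Then $\Psi$ has finite order $k\ge\lfloor rj/8d\rfloor$, and
\begin{equation}\label{e:upper}
\sum_v\log\|\Psi_k\|_v\le O(k^2/r^3)+o_r(k^2).
\end{equation}
Let $y$ run through the zeros other than $o$ of the section represented by $\Psi_k$, with multiplicities. The functions equal to $\log(\rho_v/|z|_v)$ on the discs and to zero elsewhere form a Weil function for the divisor $o$. Apply Jensen's inequality on each disc, and the product formula to the first nonzero Taylor coefficient of $\Psi_k$. This gives
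\[
\sum_v\log\|\Psi_k\|_v\ge\sum_y h_o(y)-O_r(1)\ge c_0\sum_y\hat h(y-o)-O_r(1),
\]
where $h_o$ is the height attached to $o$, $\hat h$ is the N\'eron--Tate height on $J$, and $c_0>0$. There are at most $dr$ zeros, and $\sum(y-o)$ differs from $N^{j-k}$ by a point depending only on $r$. Since $\hat h(N)>0$, the Cauchy--Schwarz inequality bounds the right side below by $c_1k^2/r-O_r(k)$ with $c_1>0$. For large $r$ this contradicts \eqref{e:upper}.
\end{proof}

The proposition applies to closed forms, after contraction with sections of $T_X(-\log C)\otimes\cO(H)$ for sufficiently ample $H$.

\subsection{Denominators on vector extensions}

Let $\Gamma$ be a commutative extension of an abelian variety by a vector group, and let $x\in\Gamma(K)$. Fix a smooth model in which $x$ is integral, outside a finite set $\mathcal S$ of places. For $v\notin\mathcal S$, let $\epsilon_v(j)\in R$ generate the smallest ideal modulo which $jx\equiv0$.

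\begin{lemma}\label{l:gcd}
Suppose that $x$ lies in no complete subgroup. Put $e_j=-\sum_{v\notin\mathcal S}\log|\epsilon_v(j)|_v$. Then $\sum_{j\le k}e_j=o(k^2)$ and $\sum_{j\le k}e_j/j=o(k)$.
\end{lemma}

\begin{proof}
By the $v$-adic logarithm, a single place contributes $O(\log j)$ to $e_j$. So we may enlarge $\mathcal S$. We may also replace $x$ by a multiple, and $\Gamma$ by a quotient of the closure of $\mathbb Zx$. Thus we assume that $\mathbb Zx$ is dense, that $\Gamma$ is an extension of an abelian variety $A'$ of dimension $a$ by $\mathbb G_a$, and that $\Gamma$ has no nonzero abelian subvariety. It then contains no complete curve. The case $a=0$ is clear, so let $a>0$.

Fix an ample symmetric bundle $\Theta$ on $A'$ and a section $\vartheta\ne0$. The class of $\Gamma$ in $H^1(A',\cO)$ is the contraction of $c_1(\Theta)$ with an invariant vector field $\partial$. Hence $\Gamma$ is the torsor of connections on $\Theta$ along $\partial$. The pull-back of $\Theta$ carries a tautological connection along an invariant lift of $\partial$. In a local fibre coordinate $\xi$ it reads $\nabla=\partial+b\,\partial_\xi+\xi$, with $b$ a local function on $A'$.

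The sections $\nabla^i\vartheta$, $0\le i<d$, are linearly independent and integral outside $\mathcal S$. They extend to sections of the ample divisor $L=\Theta+d\Gamma_\infty$ on the $\PP^1$-bundle $\Gamma\cup\Gamma_\infty$. We have $L^{a+1}=(a+1)d\,\Theta^a$. Every positive-dimensional subvariety meeting $\Gamma$ also meets $\Gamma_\infty$, so it has $L$-degree at least $d$.

Fix $s\ge1$. For large $M$ put
\[
\Sigma_M=\{y: sy\in\{0,x,\dots,Mx\}\},\qquad d=\lfloor s^{2a}M/((a+1)\Theta^a)\rfloor .
\]
We claim that no divisor $Z\in|L|$ contains $\Sigma_{(a+1)M}$. We argue as in \cite{MW}. Otherwise put $Z_0=Z\cap\Gamma$ and $Z_{i+1}=\bigcap_{y\in\Sigma_M}(Z_i-y)$. These sets are nonempty for $i\le a+1$, so $\dim Z_i=\dim Z_{i+1}$ for some $i\le a$. Let $Y$ be a component of $Z_{i+1}$ of top dimension. All translates $Y+y$, $y\in\Sigma_M$, are components of $Z_i$. By B\'ezout's inequality, the distinct ones have total degree at most $L^{a+1}$. If $Y$ is a point, this contradicts the choice of $d$. If not, there are at least $M+1$ distinct translates, since no nonzero multiple of $x$ modulo torsion stabilizes $Y$. Each has degree at least $d$, which is again impossible.

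Hence the matrix $(\nabla^i\vartheta(y))$, with $y\in\Sigma_{(a+1)M}$, has a nonzero $d\times d$ minor $\Delta$. It lies in a tensor product of $d$ fibres of $\Theta$, over a number field depending only on $s$. With the usual metrics on $\Theta$, the product formula gives
\[
-\sum_v\log\|\Delta\|_v\le d\,\big(O(M^2/s^2)+O_s(1)\big).
\]
At infinite places the fibre coordinates of the points $y$ are $O(M)$, and at any given finite place they are bounded. By Cauchy's estimates, the places in $\mathcal S$ or dividing $s$ contribute at most $O_s(d^2\log d)$ to $\sum\log\|\Delta\|_v$.

Put $k=\lfloor d/2s^{2a}\rfloor$, which is comparable to $M$ uniformly in $s$. At any other place, and for $j\le k$, the points $y$ fall into at most $s^{2a}j\le d/2$ classes modulo $\epsilon_v(j)$. So $\epsilon_v(j)^{\lfloor d/2\rfloor}$ divides $\Delta$. Therefore
\[
\Xi(k):=\sum_{v\notin\mathcal S}\max_{j\le k}\big(-\log|\epsilon_v(j)|_v\big)\le O(k^2/s^2)+O_s(k\log k).
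\]
As $s$ is arbitrary, $\Xi(k)=o(k^2)$. If $x$ has order $i$ modulo a prime power, that prime power divides $\epsilon_v(j)$ exactly when $i\mid j$. Thus
\[
\sum_{j\le k}e_j\le\sum_{i\le k}\frac ki\,\big(\Xi(i)-\Xi(i-1)\big).
\]
Both assertions follow by partial summation.
\end{proof}

\subsection{Growth of closed forms}\label{s:growth}

Cover $C$ by two affine sets $C_1\ni o$ and $C_2$. Choose rational functions $z_a,w_a$ that identify $\hX|_{C_a}$ with $C_a\times\operatorname{Spf}K[[w_a]]$. A closed form of residue $\rho$ can be written as
\[
\theta=\theta_a+dh_a,\qquad \theta_a=\rho\,\frac{dw_a}{w_a}+\alpha_a,\qquad h_a=\sum_{j\ge1}h_{a,j}w_a^j,
\]
where $\alpha_a$ is a $1$-form on $C_a$. We regard $h_j=(h_{1,j},h_{2,j})$ as a \v Cech cochain of $N^{-j}$. The series $h_1-h_2$, formed from the two charts, is a primitive of the rational form $\theta_2-\theta_1$. It converges near $C$ at every place. At almost all places, its $j$-th coefficient becomes integral after multiplication by $j$. Comparing coefficients expresses the coboundary $\delta h_j$ through this coefficient and the cochains $h_i$ with $i<j$.

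\begin{lemma}\label{l:oneplace}
At each place $v$, on a small disc about any given point of $C_a$, we have $\log^+\|h_{a,j}\|_v=o(j^2)$.
\end{lemma}

\begin{proof}
Let $v$ be infinite, and let $d_j$ be the distance from $N^j$ to the origin of $J(\mathbb C)$. Refine the cover to a finite cover by discs, and use the flat metric on $N$. Ueda's estimate \cite[Lemma 4]{Ue} says that $\|h_j\|\ll\|\delta h_j\|/d_j$.

Fix $k$, and shrink the discs by a small multiple of $1/k$ at each of the first $k$ steps. Ueda's constant for the smallest cover serves for all of them, by the coboundary relation. For $\varrho$ a smaller multiple of $1/k$, Cauchy's estimate on $|w_a|\le\varrho$ gives
\[
\|\delta h_j\|\varrho^j\ll1+\sum_{i<j}\|h_i\|\varrho^i\qquad(j\le k).
\]
Hence $\log^+\|h_k\|\le O(k\log k)+\sum_{j\le k}\log^+(1/d_j)$.

The indices with $d_j\ge k^{-2}$ contribute $O(k\log k)$. For the others, let $b_j$ be the small logarithm of $N^j$. Then $ib_j-jb_i$ is a small period, so it is zero. These indices are therefore multiples of one index $j_0$ with $d_{j_0}\le d_j$. They contribute at most $(k/j_0)\log(1/d_{j_0})$. This is $o(k^2)$, because $\log(1/d_j)=o(j^2)$ by the approximation theorem on abelian varieties \cite[\S7.3]{Se}.

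Let $v$ be finite. After a finite extension, choose a regular semistable model of $C$ on which the given point and the points outside $C_1\cap C_2$ have distinct reductions. Some power of $N$ extends with degree zero on every component. So the bundles $N^{-j}$ have extensions with finitely many multidegrees, and their norms agree, up to bounded factors, with the powers of one metric. We use the maximum of the Gauss norms of the components.

These extensions lie in a family of finite type, whose cohomology is computed by a two-term complex of vector bundles. On the generic fibre, the maximal minors of that complex vanish only at the trivial bundle. The distance from $N^j$ to the origin is $\gg|j|_v$. By the Nullstellensatz, $\|h_j\|\le(2j)^{O(1)}\|\delta h_j\|$. The change of charts gives $\|\delta h_j\|\le\max(c^j,\max_{i<j}c^{j-i}\|h_i\|)$ for some $c$. Thus $\log^+\|h_j\|=O(j\log j)$.
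\end{proof}

\begin{proposition}\label{p:moderate}
\textup{(a)} If $(X,C)$ is not of abelian type, then every closed form is moderate.

\textup{(b)} Let $g\ge2$, and let $\theta,\eta$ be independent closed forms with $\eta$ regular. If $\theta\wedge\eta$ belongs to $H^0(X,K_X+C)$, then $\theta$ and $\eta$ are moderate. The case $\theta\wedge\eta=0$ is allowed.
\end{proposition}

\begin{proof}
By Lemma \ref{l:oneplace} we may ignore finitely many places. At the others all data have good reduction, and we use Gauss norms. Recall that a nonzero section of a line bundle of degree zero on the reduction of $C$ vanishes nowhere.

(a) Choose $l$ such that $x=\cO(C)$ lies in no complete subgroup of $\Gamma=\Pic^0((l+1)C)$. We may assume that $N$ has order greater than $l$ modulo $v$. The cochain $(k+l)!\,h$ defines a global section of $\cO_{(k+l+1)C}\otimes K_v/R$.

Suppose that a section of this sheaf has order exactly $j\le k$ along $C$. Then $N^j$ is trivial modulo $v$, and $N^{j+1},\dots,N^{j+l}$ are not. Let $\varpi$ generate the annihilator of its image in $\cO_{(l+1)C}(-jC)\otimes K_v/R$. That image is a section modulo $\varpi$ with nonzero reduction. By the preceding remark the reduction is nonzero on $C$, so the section trivializes $\cO_{(l+1)C}(-jC)$ modulo $\varpi$. Hence $\varpi\mid\epsilon_v(j)$.

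It follows that $(k+l)!\prod_{j\le k}\epsilon_v(j)$ clears the denominators of the first $k$ cochains. Now apply Lemma \ref{l:gcd}.

(b) Scale $\theta$ so that $\rho\in\{0,1\}$, and write $\eta=\eta|_{C_a}+dy_a$ in the same way. The coefficient of $w_a^{j}\,dw_a/w_a$ in $\theta\wedge\eta$ is
\[
\beta_j=jh_j\,\eta|_C+\rho\,dy_j-jy_j\alpha_a,
\]
plus bilinear terms in the pairs $(h_i,y_{j-i})$ with $0<i<j$.

If $\rho=0$, put $\epsilon_v(j)=1$. If $\rho=1$, then $\theta$ defines a connection $\nabla$ on $N$. We then apply Lemma \ref{l:gcd} to the point $(N,\nabla)$ of $\Gamma=J^\natural/\mathbb G_a\,\eta|_C$, where $J^\natural$ parametrizes line bundles with connection. This is legitimate: the class of the extension $J^\natural|_B$ in $H^1(B,\cO)\otimes H^0(C,\Omega^1_C)$ has rank $g\ge2$, so $\Gamma$ does not split over $B$. We claim that
\begin{equation}\label{e:small}
|j\,\epsilon_v(j)|\max(\|h_j\|,\|y_j\|)\le\max(\|\delta h_j\|,\|\delta y_j\|,\|\beta_j\|).
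\end{equation}
Normalize the maximum on the left to be $1$, and write the right side as $|\varpi|$. We may assume $|\varpi|<1$. Modulo $\varpi$ we have $h_j=ae$ and $y_j=be$, where $e$ trivializes $N^{-j}$ and one of the constants $a,b$ is a unit.

For $\rho=0$, the independence of $\theta|_C$ and $\eta|_C$ gives $\varpi\mid j$. For $\rho=1$, write $\nabla e/e=\gamma_1\eta|_C+\gamma_2$, with $\gamma_2$ in a fixed complement of $\eta|_C$. The congruence $\beta_j\equiv0$ says that $ja+b\gamma_1\equiv0$ and $b\gamma_2\equiv0$. Hence $j\gamma_2\equiv0$, which means $\varpi\mid j\epsilon_v(j)$. This proves \eqref{e:small}.

Put $r_j=\prod_{i\le j}|i^2\epsilon_v(i)|^{1/i}$. Suppose that $\|h_i\|,\|y_i\|\le r_i^{-i}$ for $i<j$. Since $\theta\wedge\eta$ is integral, the right side of \eqref{e:small} is at most $|j|^{-1}r_{j-1}^{-j}$. So $\|h_j\|,\|y_j\|\le r_j^{-j}$, and this holds for all $j$ by induction. Finally,
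\[
\sum_v\log(1/r_k)\le\sum_{i\le k}\frac{2\log i+e_i}{i}=o(k).\qedhere
\]
\end{proof}

\subsection{Moving $C$ modulo $p$}

Assume that $(X,C)$ is of abelian type. For a finite place $v$, let $\FF$ be an algebraic closure of the residue field, and let $p$ be its characteristic. Let $m$ be the order of $\cN$ modulo $v$. It tends to infinity with $v$, and it may be divisible by $p$. For almost all $v$, the reduction of $N$ has order $nm$.

\begin{lemma}\label{l:V}
For almost all $v$, the map $\Phi$ extends to a finite morphism $\hX_R\to V$ with $\Phi^*A_R=D_R$, where $V$ is a smooth formal model of $\widehat T$ containing $A_R$ as a divisor. On $mA_R$, the model $V$ and the bundle $\cO_V(A_R)$ agree with those given by the total space of $\cN_R$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the $\mathbb G_m$-torsor of $\cO(D)$ over $\hX_R$. The canonical section makes it flat over $R[[w]]$, with fibre $D\times_AG$ at $w=0$. We construct an equivariant smooth deformation $\mathcal V$ of $G$ over $R[[w]]$, together with an equivariant map $\mathcal Y\to\mathcal V$. Then we set $V=\mathcal V/\mathbb G_m$.

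Passing from $w^j$ to $w^{j+1}$ is possible locally on $A$. Automorphisms, choices and obstructions are given by $\mathbb H^0$, $\mathbb H^1$ and $\mathbb H^2$ of the complex
\begin{equation}\label{e:complex}
\mathfrak g\otimes\cN^{-j}\otimes[\cO_A\to\phi_*\cO_D],
\end{equation}
placed in degrees $0$ and $1$.

Over $\FF$, a nontrivial $\alpha\in B$ has no cohomology on $A$. It has no section on $D$ either, because $N^i\notin B$ for $0<i<n$. For trivial $\alpha$, we have $H^0(D,\cO)=\FF$, and $H^1(A,\cO)\to H^1(C,\cO)$ is injective. Thus $\mathbb H^0=\mathbb H^1=0$ over $\FF$, and likewise over $K$. Over $R$, the group $\mathbb H^2$ is therefore torsion-free. The obstruction vanishes over $K$, so it vanishes over $R$. By uniqueness, the resulting extension has the prescribed generic fibre.

For $0<j<m$ the bundle $\cN_R^{-j}$ is acyclic. So $\mathcal V$ is uniquely trivial modulo $w^m$.
\end{proof}

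\begin{lemma}\label{l:jets}
Let $\Theta_A$ be an ample line bundle on $A$. The sections of its pull-back to $G$ generate the jets of every order at the identity.
\end{lemma}

\begin{proof}
We work over $\mathbb C$. Let $\vartheta\ne0$ be a theta function for $\Theta_A$. In suitable coordinates $(z,\zeta)$ on $\mathfrak g$, the functions $\vartheta(z+jb)e^{j\zeta}$, $j\in\mathbb Z$, represent algebraic sections. Here the image of $b$ in $A$ corresponds to $\cN$ under the polarization, so it generates a dense subgroup.

Suppose that a constant-coefficient operator $\sum_a\Delta_a(\partial_z)\partial_\zeta^a$ kills all these functions at the origin. Then $\sum_at^a(\Delta_a\vartheta/\vartheta)(z)$ vanishes at each point $(j,jb)$ where it is defined. This function is a polynomial in $t$ and the $\partial_i\log\vartheta$, with abelian functions as coefficients. So it is the pull-back of a rational function on $\mathbb G_a\times A^\natural$ under an analytic homomorphism, where $A^\natural$ is the universal vector extension of $A$.

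The image of $(1,b)$ generates a Zariski dense subgroup, since $A^\natural$ has no nonzero additive quotient. Hence $\Delta_a\vartheta=0$ for all $a$. Translating by periods gives $\Delta_a(\partial_z+\ell)\vartheta=0$ for a Zariski dense lattice of linear forms $\ell$. Taking the top degree in $\ell$, we get $\Delta_a=0$.
\end{proof}

From now on, constants implied by $\ll$ and $O(\cdot)$ depend only on $(X,C)$. We write $\omega_{\cA}$ for the module of invariant $1$-forms of a smooth group scheme $\cA$.

\begin{proposition}\label{p:pencil}
Suppose that $g\ge2$ and that \textup{(B)} fails. Fix integers $c\ge2$ and $\kappa\ge1$. For infinitely many $v$ the following statements hold.
\begin{enumerate}
\item The divisor $mD$ is the fibre over $0$ of a morphism $f\colon X_\FF\to\PP^1$ with geometrically integral generic fibre $F$. If $B\cap P$ is infinite, then $c\mid m$ and the fibre over $\infty$ has the form $cC'$.
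\item There is an abelian scheme $\cA$ over $\FF[[f]]$, with special fibre dual to $B_\FF/\langle\cN\rangle$, such that $F_{\FF((f))}$ maps to a torsor under its generic fibre. This map is injective on $H^1(\cO)$.
\item The geometric generic fibre of $\cA$ carries an ample $\mathbb Q$-divisor $\Theta$ with $\Theta^g\gg m$, with $\Theta\cdot F\ll m$, and with Seshadri constant greater than $\kappa$.
\item If $\sigma\in\omega_\cA$ and $\sigma(0)\ne0$, then $\sigma\wedge df/f$ is a section of $K_X+C$ on $\hX_\FF$. On $mD$ it equals $\Phi^*\lambda$ for a nonzero decomposable $\lambda\in\Lambda^2\mathfrak g_\FF^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{l:V}, the bundle $\cO(mD)$ has a trivialization on $mD$ that comes from $V_\FF$. The obstruction to lifting it to $X_\FF$ lies in $H^1(X_\FF,\cO)$. Its restriction to $C$ is pulled back from the corresponding obstruction on $V_\FF$, so it lies in $\Lie P_\FF\cap\Lie B_\FF$. If $B\cap P$ is finite, the obstruction therefore vanishes for almost all $v$, by Lemma \ref{l:hodge}. This gives $f$.

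If $B\cap P$ is infinite, pick $\tau\in B\cap P$ of order $c$. Since $\cN$ generates a dense subgroup of $B$, the order of $\cN\otimes\tau^{-1}$ is prime to $c$ at infinitely many places \cite[Proposition 4.1]{Per}. At such a place $c\mid m$, and $\cN^{m/c}$ is a power of $\tau$. By Lemma \ref{l:alg}, it is the restriction of a $c$-torsion bundle $L$ on $X$. The bundle $\cO((m/c)D)\otimes L^{-1}$ is trivial on $mD$. As in Lemma \ref{l:Phi}, the obstruction to lifting the trivialization from $(m/c)D$ to $X_\FF$ dies on $C$, so it vanishes for large $v$. We get a divisor $C'$ disjoint from $C$ with $cC'\sim mD$.

In both cases $H^0(mD,\cO)=\FF$. So $f_*\cO=\cO$, and $F$ is geometrically integral.

(2) The vanishing of $\mathbb H^0$ and $\mathbb H^1$ for \eqref{e:complex} shows that $f$ descends to $V_\FF$. So $\chi=f/w^m$ is a unit on $\mathcal V_\FF$. After scaling, it restricts to a character of $G_\FF$. The kernel $\widetilde A$ of this character is the abelian variety dual to $B_\FF/\langle\cN\rangle$.

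The $\mu_m$-torsor $\widetilde V=\{\chi=1\}$ over $V_\FF$ is smooth and proper over $\FF[[w]]$, where $w^m=f$, and its special fibre is $\widetilde A$. It is thus a torsor under a formal abelian scheme. The group $\mu_m$ acts on $\widetilde A$ by translations. Hence the classifying map to the deformation space of $\widetilde A$ is $\mu_m$-invariant, and the abelian scheme descends to $\FF[[f]]$.

The pull-back $\widetilde X$ of $\widetilde V$ to $\hX_\FF$ is a flat curve over $\FF[[w]]$. Its generic fibre is $F_{\FF((w))}$, and its special fibre is $\widetilde D=D\times_A\widetilde A$. The map $H^1(\widetilde A,\cO)=H^1(A,\cO)\to H^1(\widetilde D,\cO)$ is injective, so the same holds on generic fibres. Algebraizability follows from the ample bundle constructed next.

(3) The Pontryagin power $\Theta_A=(\phi_*[C])^{*(g-1)}$ is ample, because $\phi(C)$ generates $A$. Choose an origin on $\widetilde V$. Push the structure sheaf forward along the sum map $\widetilde X^{g-1}\to\widetilde V$, and take the determinant of this perfect complex. The result is a line bundle whose class on $\widetilde A$ is a positive multiple of the pull-back of $\Theta_A$. Rescale it to a $\mathbb Q$-divisor $\Theta$ with exactly that class. Then $\Theta^g=m\Theta_A^g$ and $\Theta\cdot F=m\,\Theta_A\cdot D$.

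By Lemma \ref{l:jets}, for almost all $v$ the sections of $\Theta_A$ generate $(\kappa+1)$-jets at the identity of $G_\FF$, and hence of $\widetilde A$. The bound on the Seshadri constant passes to the generic fibre, by openness of ampleness on the blow-up of the origin.

(4) The relative cotangent bundle of $\mathcal V_\FF$ descends to $\Omega^1_V(\log A)$. Its quotient by $d\chi/\chi=df/f$ is $\omega_\cA\otimes\cO_V$. So $\sigma\wedge df/f$ is a nowhere vanishing, pointwise decomposable logarithmic $2$-form on $V_\FF$. By Lemma \ref{l:V}, every logarithmic $2$-form on $mA_\FF$ belongs to $\Lambda^2\mathfrak g_\FF^*$.
\end{proof}

\subsection{Descent of the abelian scheme}\label{s:descent}

The curve $F$ is regular, although possibly not smooth. Let $\cJ=\Pic^0(F)$. Proposition \ref{p:pencil} gives a homomorphism $\cJ\to\cA$ over $\FF((f))$. Its cotangent map $\omega_\cA\to H^0(\omega_F)$ is the pull-back of forms, where $\omega_F$ is the dualizing sheaf. The next result is an analogue of the Castelnuovo--Severi uniqueness theorem, with abelian varieties as targets.

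\begin{proposition}\label{p:descent}
Suppose that $\kappa$ and $p$ are sufficiently large and that $\omega_\cA\to H^0(\omega_F)$ is injective. Then $\cJ\to\cA$ is defined over $\FF(f)$, up to an isogeny of degree prime to $p$.
\end{proposition}

\begin{proof}
The homomorphism is smooth. Let $\mathcal P$ be the identity component of its kernel. The \'etale isogeny $\cJ/\mathcal P\to\cA$ splits over $F$ geometrically. By Artin--Schreier theory and the injectivity on $H^1(\cO)$, its degree is prime to $p$. We replace $\cA$ by $\cJ/\mathcal P$. This preserves $\omega_\cA$ and Proposition \ref{p:pencil}(3).

Geometrically, $\mathcal P$ is the preimage of an abelian subvariety of the maximal abelian quotient of $\cJ$. Abelian subvarieties are rigid, so $\mathcal P$ is defined over $\overline{\FF(f)}\cap\FF((f))$. This is the henselization $\KK_0$ of $\FF(f)$ at $0$. Let $\KK$ be its separable closure. Let $\mathcal P_i$, $i\in I$, be the conjugates of $\mathcal P$ over $\FF(f)$. Put $\cA_i=\cJ_\KK/\mathcal P_i$ and $W_i=\omega_{\cA_i}\subset H^0(\omega_F)$. Each $\cA_i$ has a divisor $\Theta_i$ as in Proposition \ref{p:pencil}(3). We must show that all the $\mathcal P_i$ coincide.

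We now write $F$ for $F_\KK$. Every divisor on $F_{\KK_0}$ has degree divisible by $m$, since the special fibre is $mD$. Consequently:

\begin{itemize}
\item[$(\dagger)$] A finite set of closed points of $F$, or a subbundle of $W_i\otimes\cO_F$, has degree divisible by $m$ if it is invariant under the Galois stabilizer of $i$.
\end{itemize}

\emph{Step 1: slopes.} After a Frobenius pull-back, a bundle on the normalization of $F_{\overline\KK}$ has a Harder--Narasimhan filtration with strongly semistable quotients \cite[Theorem 2.7]{La}. Tensor products and symmetric powers of these quotients are semistable \cite{RR}. By \emph{slopes} we mean the slopes of this filtration, normalized back to $F$.

Suppose that two consecutive slopes differ by at least a fixed positive multiple of $m$. We claim that, for large $p$, the corresponding subbundle is defined on $F$. It is defined on the pull-back by some power of the absolute Frobenius of $F$; take the least power. If that power is positive, Cartier descent shows that the second fundamental form is nonzero. This form takes values in $\Omega^1_X|_F$, which embeds in a sum of line bundles of degree $O(m)$. So $p$ times the gap is $O(m)$, a contradiction.

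Put $\delta=1/g^2$ and $M_i=\ker(W_i\otimes\cO_F\to\omega_F)$. We claim that all slopes of $M_i$ are at most $-\delta m$. Otherwise, cut the filtration at the first gap of size at least $\delta m$, or at its end if there is none. This gives a nonzero invariant subbundle on $F$ with degree in $(-m,0]$. By $(\dagger)$ it has degree zero. It is then spanned by a subspace of $W_i$, contrary to injectivity.

\emph{Step 2: the inductive setting.} We show by induction on $r$ that the groups $\mathcal P_i$ have the same intersection with the kernel $\cJ_r$ of the $r$-th Frobenius. This suffices, since they are smooth and connected. Assume the statement for some $r\ge0$, and put $q=p^r$.

For $i,j\in I$, let $Y=Y_{ij}$ be the quotient of $\cA_i\times\cA_j$ by the image of $\cJ_r$. This image is the graph of an isomorphism of Frobenius kernels. Hence $Y\to\cA_i^{(q)}$ is smooth with kernel $\cA_j$, and $Y\to\cA_j^{(q)}$ restricts to Frobenius on that kernel. The homomorphism $\cJ^{(q)}\to Y$ gives a map
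\[
\omega_Y\longrightarrow H^0(\omega_F)^{(q)}\subset H^0(F,\omega_F^{q}).
\]
Its image $U_{ij}$ contains $W_i^{(q)}$ and $W_j^{(q)}$. Moreover,
\begin{equation}\label{e:triangle}
U_{ij}\subset U_{il}+U_{lj}.
\end{equation}
Indeed, the quotient of $\cA_i\times\cA_l\times\cA_j$ by the image of $\cJ_r$ equals $Y_{il}\times_{\cA_l^{(q)}}Y_{lj}$, and it maps onto $Y_{ij}$.

Let $M=\ker(\omega_Y\otimes\cO_F\to\omega_F^q)$, with slopes $-\mu_1\ge\dots\ge-\mu_{2g-1}$. They are nonpositive. The kernel of the projection
\[
M\to(\omega_Y/W_i^{(q)})\otimes\cO_F\cong\cO_F^g
\]
is the $r$-th Frobenius pull-back of $M_i$. By Step 1, a subsheaf of $M$ of degree greater than $-\delta qm$ injects into $\cO_F^g$. The same holds on Frobenius covers, with normalized degrees. In particular $\mu_{g+1}\ge\delta qm/2g$.

\emph{Step 3: we have $\mu_g\ll m/\kappa$.} Work over $\overline\KK$, and assume $\mu_g>0$. Let $F'$ be the normalization of $F^{(q)}$. The bundle $M$ is the Frobenius pull-back of the conormal bundle $M'$ of $F'\to Y$. Let $L_1,L_2$ be the pull-backs of $\Theta_i^{(q)},\Theta_j^{(q)}$ to $Y$. They have degree $O(m)$ on $F'$. On the fibres of $Y\to\cA_i^{(q)}$, the Seshadri constant of $L_2$ exceeds $q\kappa$.

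Take $\nu$ large and divisible. By Serre vanishing, there is a subspace $E_2\subset H^0(Y,\nu L_1+\nu L_2)$ that maps isomorphically onto the $q\kappa\nu$-jets along the fibre through a general point of $F'$. Put $E_1=H^0(\cA_i^{(q)},\nu\Theta_i^{(q)})$. Then
\[
\dim E_1\otimes E_2\gg m\,\nu^g(q\kappa\nu)^g .
\]
By Step 1, a nonzero element of $E_1$ has order $O(\nu)$ along the image of $F'$. Given a nonzero element of $E_1\otimes E_2$, first take its leading term in the normal directions of $F'$ in $\cA_i^{(q)}$, and then its jet along the fibre. The choice of $E_2$ shows that its order along $F'$ in $Y$ is $O(q\kappa\nu)$. Filtering by this order, we obtain
\[
\dim E_1\otimes E_2\le\sum_{k\ll q\kappa\nu}h^0\big(F',S^kM'\otimes\cO(2\nu L_1+\nu L_2)\big).
\]
The bundle $S^kM'$ lies in a trivial bundle. So each term is at most $O(m\nu)$ times the rank of the subsheaf generated by global sections. By the slope filtration, the sum of these ranks is at most the number of exponent vectors $(k_a)$ with $\sum k_a\ll q\kappa\nu$ and $\sum k_a\mu_a\ll qm\nu$. Here $k_g\ll qm\nu/\mu_g$, and $k_a\ll\nu$ for $a>g$. Thus
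\[
m\,\nu^g(q\kappa\nu)^g\ll m\nu\cdot(q\kappa\nu)^{g-1}\cdot\frac{qm\nu}{\mu_g}\cdot\nu^{g-1},
\]
which is the claim.

\emph{Step 4: removing the poles.} For large $\kappa$, Steps 1--3 give a subbundle of $M$ of rank $g$, defined on $F$, with degree greater than $-\delta m/3$. It injects into $\cO_F^g$. Let $(\eta_{i,a})$ be a basis of $W_i$. By Cramer's rule, each $\zeta\in U_{ij}$ can be written as
\[
\zeta=\sum_au_a\,\eta_{i,a}^{\,q},
\]
where the rational functions $u_a$ have poles bounded by one divisor of degree less than $\delta m/3$, independent of $\zeta$. By Step 1, there is no nontrivial relation $\sum u_a\eta_{i,a}^q=0$ with poles bounded by a divisor of degree less than $\delta m$. So the representation is unique.

Let $Z_{ij}$ be the set of poles that occur as $\zeta$ varies. It has degree less than $\delta m/3$, and it depends equivariantly on $(i,j)$. Substituting one representation into another, \eqref{e:triangle} and uniqueness give
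\[
Z_{ij}\subset Z_{il}\cup Z_{lj}\qquad\text{for all }l\in I .
\]
For fixed $i$, consider the points that lie in $Z_{il}$ for at least half of the indices $l$. They form an invariant set of degree less than $m$, which is empty by $(\dagger)$. The same holds for the sets $Z_{lj}$ with $j$ fixed. The displayed inclusion now forces $Z_{ij}=\emptyset$.

Thus $U_{ij}=W_i^{(q)}$. The maps from $\cJ_{r+1}/\cJ_r$ to $Y_{ij}$ and to $\cA_i^{(q)}$ therefore have the same kernel, since this is detected on Lie algebras. If a scheme-valued point of $\cJ_{r+1}$ dies in $\cA_i$, it dies in $Y_{ij}$. It then dies in $\cA_j$, which injects into $Y_{ij}$. This completes the induction.
\end{proof}

\section{Proof of Main Theorem}

In Sections \ref{s:nonab}--\ref{s:complex} we assume that $N$ is non-torsion, that $(*')$ holds, and that there is a closed form of residue one. We also assume that (A) and (B) fail, and we prove (C). Closed forms form a finite-dimensional space defined by linear equations. So one of residue one exists over any field of definition of $(X,C)$. We begin with a number field.

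\subsection{Case of non-abelian type}\label{s:nonab}

By Proposition \ref{p:moderate}(a), the form is moderate. By Proposition \ref{p:lef} and Lemma \ref{l:alg}, it is rational. This contradicts Lemma \ref{l:rat}. Hence $(X,C)$ is of abelian type, and $B\not\subset P$ by Lemma \ref{l:Phi}.

\subsection{Case $g\ge2$}\label{s:g2}

We show that this case does not occur. We start with a lifting principle. Let $\mathcal E$ be either $0$ or $H^0(X,K_X+C)$. Suppose that, for infinitely many $v$, there is a nonzero decomposable $\lambda\in\Lambda^2\mathfrak g_\FF^*$ such that $\Phi^*\lambda$ agrees on $mD$ with an element of $\mathcal E_\FF$.

For fixed $k$, agreement on $kD$ defines a closed subset of the Grassmannian of planes in $\mathfrak g^*$. Since $m\to\infty$, this subset has points in infinitely many characteristics, so it is nonempty over $\overline{\mathbb Q}$. These subsets decrease with $k$. Hence there are independent $\theta,\eta\in\Phi^*\mathfrak g^*$, with $\eta$ regular, such that $\theta\wedge\eta\in\mathcal E$. By Propositions \ref{p:moderate}(b) and \ref{p:lef} and Lemmas \ref{l:alg} and \ref{l:rat}, both are holomorphic forms on $X$. For $\mathcal E=0$ this contradicts $(*')$. In either case it implies that $B\cap P$ is infinite.

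Now take the places given by Proposition \ref{p:pencil}, with $c$ and $\kappa$ large. By part (4) and the principle for $\mathcal E=0$, the map $\omega_\cA\to H^0(\omega_F)$ is injective at almost all of them. By Proposition \ref{p:descent}, we may regard $\cA$ as the N\'eron model over $\PP^1$ of a quotient of $\cJ$.

This quotient is not constant. Otherwise its dual would come from $\Pic^0(X_\FF)$. Specializing torsion points to $\widetilde D$ would then give $B_\FF\subset P_\FF$, which is false for almost all $v$.

The degree of $\omega_\cA$ is nonnegative, and it vanishes only for isotrivial abelian schemes \cite[Chapter XI]{MB}. Over $\PP^1$ these are constant. So $\omega_\cA$ has a summand $\cO(b)$ with $b\ge1$. Choose a global section $\sigma$ with $\sigma(0)\ne0$ and $\sigma(\infty)=0$, and put
\[
\Omega=\sigma\wedge df/f\ne0 .
\]

N\'eron forms pull back to sections of the relative dualizing sheaf of any regular model. Indeed, the Picard stack of a relative curve is smooth. The N\'eron mapping property, applied to a smooth atlas, gives $R^1f_*\cO\to\Lie\cA$, and we dualize. Thus $\Omega$ is regular away from $C$. By Proposition \ref{p:pencil}(4), it belongs to $H^0(X_\FF,K_X+C)$. The principle now shows that $B\cap P$ is infinite. Hence the fibre of $f$ over $\infty$ is $cC'$.

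Put $t=1/f=u^c$. The normalized base change of $X_\FF$ to the $u$-line is \'etale over $X_\FF$. For large $p$, the reduction of $\cA$ at $t=0$ becomes semistable over a tame extension whose degree $e$ is bounded in terms of $g$. We may assume $c>e$. The jumps $j$ of $\cA$ lie in $[0,1)\cap\frac1e\mathbb Z$, and the base change $t=u^c$ changes the module of N\'eron forms by the elementary divisors $u^{\lfloor cj\rfloor}$; see \cite[\S5]{Ed} and \cite[\S4]{HN}.

These exponents are at most $c-2$. So $u^{c-2}\sigma/t$ is a N\'eron form after base change, and
\[
\Omega=-c\,u\cdot(u^{c-2}\sigma/t)\wedge du
\]
vanishes along $u=0$. It follows that $K_X+C-C'$ is effective on $X_\FF$. But $C'\equiv(m/c)D$, so this divisor has negative degree for large $m$. This is a contradiction.

\subsection{Case $g=1$}\label{s:g1}

Now $\Phi\colon\hX\to\widehat T$ is finite and flat, say of degree $d$. Let $H$ be very ample on $X$. The sections $\Phi^*\Nm_\Phi(s)$, for $s\in H^0(X,H)$, belong to one line bundle on $\hX$ and span a finite-dimensional space. They give the Chow coordinates of the fibre of $\Phi$ through a variable point.

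Choose $o$ so that $\phi$ is \'etale along $\phi^{-1}\phi(o)$, and choose $s_0$ with no zero on this fibre. We claim that
\begin{equation}\label{e:norm}
\Phi^*\Nm_\Phi(s)/\Phi^*\Nm_\Phi(s_0)
\end{equation}
is moderate. At almost all places it is integral, because the finite morphism of Lemma \ref{l:V} is flat.

Consider one of the remaining places. Let $\eta,\theta\in\Phi^*\mathfrak g^*$ be nonzero forms with residues $0$ and $1$. At each point of $\phi^{-1}\phi(o)$, the functions $\int\eta$ and $\exp\int\theta$, suitably normalized, are formal coordinates in which $\Phi$ is $(z,w)\mapsto(z,w^n)$. By Lemma \ref{l:oneplace}, their $j$-th coefficients are bounded by $e^{o(j^2)}$. Such bounds are preserved by composition and inversion, as one sees by truncating at order $k$ and rescaling $w$ by $e^{-o(k)}$. The norm is a product of composites of $s/s_0$ with these coordinate changes. The claim follows.

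By Proposition \ref{p:lef} and Lemma \ref{l:alg}, the functions \eqref{e:norm} are rational. The rest of this subsection uses only that fact, so it is also valid over $\mathbb C$.

The fibres of $\Phi$ define a map $\widehat T\to\operatorname{Hilb}^d(X)$. It is a monomorphism because $\Phi$ is faithfully flat, and so it is a closed immersion on each thickening of $A$. Its composite with $\Phi$ is a rational map on $X$. Hence the Zariski closure of its image is a surface. The normalization of this surface is smooth along a copy $E$ of $A$, with completion $\widehat T$. Resolve the singularities, and successively contract the $(-1)$-curves that miss $E$. We obtain a smooth projective surface $S$ and a dominant map $\pi\colon X\dashrightarrow S$, regular near $C$, with $\pi^*E=nC$ there.

It remains to identify $S$. If $q(S)>0$, Lemma \ref{l:hodge} shows that $\Pic^0(S)\to\Pic^0(E)$ is onto, and then $B\subset P$. Thus $q(S)=0$. The residue sequence gives $K_S+E\sim Z$, with $Z$ effective and disjoint from $E$.

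Every nonzero effective divisor disjoint from $E$ has negative square. Otherwise it would be numerically proportional to $E$, and $\cN$ would be torsion. If $Z\ne0$, then $K_S\cdot Z=Z^2<0$, so $Z$ contains a $(-1)$-curve. This was excluded. Therefore $-K_S=E$ is nef, and $K_S^2=0$. By Castelnuovo's criterion $S$ is rational. It has no curve of square less than $-2$, so it is a nine-point blow-up of $\PP^2$. The image of $E$ is a smooth cubic, and every centre lies on its strict transform. This is (C).

\subsection{Case of arbitrary complex coefficients}\label{s:complex}

Spread $(X,C)$ out over a smooth variety defined over a number field. We enlarge the function field of this base whenever necessary. Call a closed point $b$ \emph{good} if specialization is bijective on $\NS(X\times J\times J)_{\mathbb Q}$, and is injective on prescribed finitely generated subgroups of $J$ and of $J/P$. By the theorems of Andr\'e \cite[Theorem 5.2]{An} (see also \cite[\S8]{MP}) and N\'eron \cite[\S11.1]{Se}, these conditions hold on a Hilbert subset. So good points are Zariski dense.

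We include $\operatorname{End}(J)N$ among the prescribed subgroups. At a good point, $N_b$ is then non-torsion and its group $B$ is the specialization $B_b$. Closed forms specialize, because $H^0(C_b,N_b^{-j})=0$ makes the cochains $h_j$ of Section \ref{s:growth} regular at $b$, by induction on $j$. Condition $(*')$ is open, so we may assume it for all $b$.

Every good fibre is of abelian type: this is clear in cases (A) and (B), and otherwise it is Section \ref{s:nonab}. For fixed $k$, being of abelian type says that $\Pic^0(kC)$ splits over $B$ and that the splitting contains $\cO_{kC}(D)$. This condition is constructible. So $(X,C)$ is of abelian type, and $B\not\subset P$. The map $\Phi$ specializes at good points, because the bundles $\cN_b^{-j}$ are acyclic.

Let $u=s_1/s_0$ be a ratio of sections of a line bundle on $\hX$, with $s_0|_C\ne0$, all of which specialize at good points. Enlarge the prescribed subgroups to account for the zeros of $s_0|_C$ and for the restrictions of generators of $\NS(X)$. We claim that \emph{if $u_b$ is rational for a dense set of good points, then $u$ is rational}.

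Let $Z_b$ be the polar divisor of $u_b$. We have $Z_b^2\ge0$, and $Z_b|_{C_b}$ is one of the finitely many subdivisors of the divisor of $s_0|_{C_b}$. So the classes of the $Z_b$ lie in finitely many cosets of
\[
\ker\big(\NS(X)_{\mathbb Q}\to(\Pic(C)/P)_{\mathbb Q}\big).
\]
This kernel lies in $C^\perp$ and does not contain $C$, so it is negative definite. The classes are integral and have nonnegative square. Hence they are finite in number, and $u_b$ is a quotient of forms of bounded degree. The linear equation $Q_0s_1=Q_1s_0$ in forms of that degree then has a nonzero solution at the generic point, on every $kC$ and hence on $\hX$. This proves the claim. We apply it to finitely many functions, fixed in advance.

Suppose that (B) holds for a dense set of good points. On the double cover, the difference of the two copies of $C_b$ is numerically trivial and anti-invariant. So $B_b$ comes from the anti-invariant part of the Picard variety of an equivariant resolution. Every regular $\eta\in\Phi^*\mathfrak g^*$ therefore specializes to an anti-invariant holomorphic form, and $\eta_b^{\otimes2}$ is rational on $X_b$. By the claim, $\eta$ is algebraic. By Lemmas \ref{l:alg} and \ref{l:rat}, it is holomorphic on $X$. This gives $B\subset P$, a contradiction.

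Thus (A) and (B) both fail for a dense set of good points. Section \ref{s:g2} gives $g=1$. By Section \ref{s:g1} and the claim, the functions \eqref{e:norm} are rational on $X$. The end of Section \ref{s:g1} now gives (C).

\subsection{End of the proof, and the corollaries}\label{s:end}

If $C$ has infinite type and $N$ is torsion, then $C$ supports a fibre \cite[Theorem 5.1, p.~109]{Ne}, so (A) holds. If $N$ is non-torsion, infinite type gives a closed form of residue one. We have shown that such a form implies (A), (B) or (C).

Conversely, in case (A) a power of $\cO(C)$ agrees near $C$ with a numerically trivial bundle on $X$. Case (B) reduces to (A) on a resolution of $X'$. In case (C), the bundle $\cO_S(E)$ has a flat metric near $E$ \cite[Theorem 1.1]{CFSTZ}. In every case $\cO(C)$ has a flat metric near $C$, so the type is infinite. This proves the Main Theorem.

With such a metric, the small level sets of the norm of the canonical section are compact Levi-flat hypersurfaces in $X\setminus C$. So $X\setminus C$ is not Stein. It is not Stein either if it contains a compact curve. If $C$ meets every other curve and (B) and (C) fail, then (A) fails too. The type is then finite, and $X\setminus C$ is Stein \cite{Ue,Ne}. This is the first corollary.

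For the second, $(*)$ is vacuous. The branch curve in (B) would miss $C$, so it is empty. The cover is then \'etale by purity, which is impossible on a simply connected surface. \qed

\section{Examples}\label{s:ex}

All three cases occur with non-torsion normal bundle and with curves of arbitrarily large genus.

\emph{Case} (A). Take a section of $\PP(\cO\oplus L)$ given by a summand, where $L$ is a non-torsion bundle of degree zero on an elliptic curve. Pull it back to a double cover branched along a general very ample curve.

\emph{Case} (B). Let $\iota$ be a fixed-point-free involution of a curve of genus at least three. Let $L$ be a bundle of degree zero such that $L\otimes\iota^*L^{-1}$ is non-torsion. Then $\iota$ lifts to $\PP(L\oplus\iota^*L)$ and exchanges the two distinguished sections. Let $X$ be the quotient, and let $C$ be their common image. The norm of $L\otimes\iota^*L^{-1}$ is trivial, so $(*)$ holds although $X$ has an irrational pencil. The complement has no compact curve and is not Stein.

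\emph{Case} (C). Take a double cover of a general nine-point blow-up, branched along a general very ample curve. There are also rational examples in genus three. Let a smooth plane quartic be invariant under a linear involution, and blow up eight general orbits on it. The quotient of the quartic is an anticanonical curve on a quadric cone. Resolving the vertex and blowing up the eight image points gives the surface $S$.

\section{Surfaces with irrational pencils}\label{s:pencil}

Suppose that $X$ maps onto a curve of genus at least two and that $\pi_*N$ is non-torsion. We expect infinite type to imply (A) in this situation, but we do not prove it.

The hypothesis $(*)$ entered only in Section \ref{s:g2}, to ensure that $\omega_\cA\to H^0(\omega_F)$ is injective. This is automatic when $p\nmid m$, since $\sigma\wedge df/f$ then has nonzero residue along $C$. Over number fields, the hypothesis could therefore be dropped if infinitely many of the places in Proposition \ref{p:pencil} satisfied $p\nmid m$. That assertion is closely related to the conjecture of Totaro \cite{To} on the orders of reductions of abelian varieties.

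\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem{BV} E. Bombieri, J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).

\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem{Br} M. Brunella, \emph{On K\"ahler surfaces with semipositive Ricci curvature}, Riv. Mat. Univ. Parma 1 (2010).

\bibitem{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang, \emph{Compact K\"ahler surfaces with semipositive anticanonical bundle}, arXiv:2609.26716.

\bibitem{CLPT} B. Claudon, F. Loray, J. V. Pereira, F. Touzet, \emph{Compact leaves of codimension one holomorphic foliations on projective manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Ed} B. Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992).

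\bibitem{Fe} S. Feklistov, \emph{On the complement of nef divisors on projective manifolds}, arXiv preprint (2025).

\bibitem{HN} L. H. Halle, J. Nicaise, \emph{Motivic zeta functions of abelian varieties, and the monodromy conjecture}, Adv. Math. 227 (2011).

\bibitem{Ha} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem{KT} T. Koike, M. Takakura, \emph{Ueda-type linearization of global complete intersections in compact K\"ahler manifolds}, arXiv:2612.34962.

\bibitem{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem{MW} D. Masser, G. W\"ustholz, \emph{Zero estimates on group varieties I}, Invent. Math. 64 (1981).

\bibitem{MP} D. Maulik, B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

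\bibitem{Ne} A. Neeman, \emph{Ueda theory: theorems and problems}, Mem. Amer. Math. Soc. 81 (1989), no. 415.

\bibitem{Og} A. Ogus, \emph{The formal Hodge filtration}, Invent. Math. 31 (1976).

\bibitem{Pe} J. V. Pereira, \emph{Fibrations, divisors and transcendental leaves}, J. Algebraic Geom. 15 (2006).

\bibitem{Per} A. Perucca, \emph{Prescribing valuations of the order of a point in the reductions of abelian varieties and tori}, J. Number Theory 129 (2009); numbering as in arXiv:0712.2812.

\bibitem{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).

\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{To} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem{Ue} T. Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. 22 (1983).

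\end{thebibliography}

\end{document}
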